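\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}

\def\FF{{\mathbb F}}
\def\R{{\mathbb R}}
\def\K{{\mathcal K}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\size{\operatorname{size}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Inner automorphisms and distances in $Out(\FF_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For an element $g$ of the free group $\FF_n$ let $\|g\|$ be the word
length in $Aut(\FF_n)$ of conjugation by $g$. We show that the word
length of any automorphism $\phi$ is comparable to the maximum of
$\|\phi(a)\|$ over a basis. More generally, for every finite set $U$
the shortest automorphism that agrees with $\phi$ on $U$ has length
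comparable to the maximum of $\|\phi(u)\|$ over $U$. It follows that
the word metric on $Out(\FF_n)$ can be read off from the orbit of a
single conjugacy class, and that word length in $Aut(\FF_n)$ is
coarsely monotone under passing to subwords.
\end{abstract}

\section{Introduction}

Distances in a mapping class group are known up to a bounded factor,
thanks to the formula of Masur and Minsky \cite{MM2} in terms of
subsurface projections. Much of their machinery now exists for the
outer automorphism group of the free group
$\FF_n=\gen{a_1,\dots,a_n}$. The free factor and free splitting
complexes are hyperbolic \cite{F,S}, and Bestvina and Feighn \cite{BF}
defined subfactor projections (see also \cite{taylor}). They obtained:

\begin{thm}[\cite{BF}]\label{product}
There is an isometric action of $Out(\FF_n)$, $n\geq 3$, on a product
of finitely many hyperbolic spaces in which all exponentially growing
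elements have positive translation length.
\end{thm}

This action does not estimate distances. As is pointed out in
\cite{BF}, it cannot see the automorphisms $a\mapsto a$, $b\mapsto b$,
$c\mapsto cw$ with $w\in\gen{a,b}$. Word length is subtle even on this
subgroup, since $w$ can be exponentially long when the automorphism is
short. Examples of this kind are behind the exponential Dehn function
of $Out(\FF_n)$ and the distortion of free factor stabilizers
\cite{BV,HML}. Moreover, Qing and Rafi \cite{QR} showed that folding
paths need not be quasi-geodesics in $Out(\FF_n)$, and that
quasi-geodesics may be forced to backtrack in a subfactor.

The Lipschitz metric on Outer space is much better understood, because
it is controlled by a few loops.

\begin{thm}[White, see \cite{FM}]\label{white}
The Lipschitz distance from a marked graph $\Gamma$ to a marked graph
$\Gamma'$ is the logarithm of the largest factor by which a loop
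crossing each edge of $\Gamma$ at most twice is stretched.
\end{thm}

In this paper we prove an estimate of the same type for the word
metric. Fix a finite generating set of $Aut(\FF_n)$ and write $|\phi|$
for word length. For $g\in\FF_n$ let $i_g$ be conjugation by $g$ and put
$$\|g\|=|i_g|.$$
For a finite set $U\subset\FF_n$ let $|\phi|_U$ be the least length of
an automorphism that agrees with $\phi$ on $U$.

\begin{main}
Let $n\geq 2$. For every nonempty finite set $U\subset\FF_n$ there is a
constant $C$ so that for all $\phi\in Aut(\FF_n)$
$$\frac 12\max_{u\in U}\|\phi(u)\|-C\ \leq\ |\phi|_U\ \leq\
C\max_{u\in U}\|\phi(u)\|.$$
In particular, $|\phi|$ is comparable to $\max_i\|\phi(a_i)\|$.
\end{main}

The first inequality is immediate from $i_{\psi(u)}=\psi
i_u\psi^{-1}$. The second is proved for a basis in Section \ref{bases}
and in general in Section \ref{sets}. It is a linear bound for
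Whitehead's problem of carrying $U$ to a given tuple, where the tuple
is measured by $\|\cdot\|$. This norm can be as small as the logarithm
of the ordinary length.

For a conjugacy class $\alpha$ let $\|\alpha\|$ be the least norm of a
representative. We write $\asymp$ for equality up to multiplicative and
additive constants.

\vskip 0.3cm
\noindent
{\bf Theorem \ref{one class}.} {\it If the conjugacy class $\alpha$ has
finite stabilizer in $Out(\FF_n)$, then $|\Phi|\asymp\|\Phi(\alpha)\|$
for $\Phi\in Out(\FF_n)$.}
\vskip 0.3cm

Here is an example that shows what has to be overcome. Let $\theta$ be
the automorphism $a\mapsto ab$, $b\mapsto a$ and let $g_k=\theta^k(a)$.
One can write $i_{g_k}$ by spelling out $g_k$ letter by letter. One can
also write it as $\theta^ki_a\theta^{-k}$, which is a path that visits a
basis containing $g_k$. But there is a third way: apply $\theta^j$,
spell out $g_{k-j}$, and return. When $k-j$ is about $\log k$ this is
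still a word of length $O(k)$, and it never comes close to a basis
containing $g_k$. So a short word for $i_{\phi(a)}$ need not contain a
short word for $\phi$. In general the words for different generators
also have nothing to do with each other.

We fold one basis onto the other and drag the whole fold sequence along
a short word for one of the inner automorphisms. Our two main technical
lemmas correspond to the two kinds of steps in the example.
\begin{itemize}
\item The part of the fold sequence that is destroyed along the way has
  its endpoints at a distance at most proportional to the time it takes
  to destroy it (Lemma \ref{dying}).
\item The part that is not destroyed is being spelled out. Most of it
  then satisfies the hypothesis with half the constant (Lemma
  \ref{halving}).
\end{itemize}

The following consequence does not mention inner automorphisms.

\vskip 0.3cm
\noindent
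{\bf Theorem \ref{subwords}.} {\it There is $C=C(n)$ with the following
property. If each $\phi(a_i)$ is a product of at most $k$ subwords of
the reduced words $\psi(a_j)^{\pm1}$, then $|\phi|\leq Ck(|\psi|+1)$.}
\vskip 0.3cm

The Main Theorem reduces the word metric on $Aut(\FF_n)$ to its
restriction to $\FF_n$. It falls short of a formula in terms of
projections, and it does not give an algorithm for estimating
$\|g\|$. See Section \ref{remarks}.

Several of our tools are borrowed. Maps with three gates, and the idea
of dragging a fold sequence along a path of collapses and expansions,
come from Handel and Mosher \cite{S}; see also the appendix of
\cite{BF}. Restriction to minimal subtrees is used as in \cite{HML}.
The doubling in Lemma \ref{mixing} is an elementary relative of the Two
Over All theorem \cite{HM2}. The step from bases to finite sets uses the
shortening argument of Rips and Sela \cite{RS}.

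\section{Review}\label{review}

\noindent{\it Convention.} {\it Bounded} means bounded in terms of $n$,
and $x\lesssim y$ means that $x\leq Cy$ with $C$ bounded.
\vskip 6pt

A {\it tree} is a simplicial tree with a free minimal action of $\FF_n$
and no vertices of valence 2, taken up to equivariant isomorphism. It
has at most $3n-3$ orbits of edges. All maps are equivariant. We do not
distinguish between an invariant subgraph of a tree and its image in the
quotient graph, and crossings of an edge are counted in the quotient. A
{\it collapse} is a map between trees that collapses a (possibly empty)
forest of the quotient graph. If $A$ is a nontrivial finitely generated
subgroup, $T_A$ is its minimal subtree in $T$.

Let $\K$ be the graph whose vertices are pairs $(T,p)$, with $p$ a
vertex of the tree $T$, and whose edges are the collapses that preserve
base vertices. This is a version of the spine of Auter space
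\cite{CV,HV}. It is connected and locally finite, and $Aut(\FF_n)$ acts
on it properly with finite quotient. Denote its metric by $d$. For
vertices $p,q$ of $T$ put
$$\delta_T(p,q)=d((T,p),(T,q)).$$
This is an $\FF_n$-invariant metric, and it is bounded on edges. We also
write $\delta_T(\sigma)$ for a segment $\sigma=[p,q]$. Let $R$ be the
Cayley tree of the basis $a_i$ and $R_\phi$ that of the basis
$\phi(a_i)$. Then
$$d((R,1),(R_\phi,1))\asymp|\phi|\qquad\text{and}\qquad
\delta_R(1,g)\asymp\|g\|.$$

A {\it path} is a sequence of trees $T^0,T^1,\dots,T^m$ in which
consecutive terms are related by a collapse, in one direction or the
other. A {\it track} is a sequence of vertices $p^t\in T^t$ that
correspond under these collapses. We will use the following remarks
freely.
\begin{itemize}
\item The centers of three given points of $\partial\FF_n$ form a
  track. So if $T^m=T^0$, every vertex of $T^0$ lies on a closed track.
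\item The medians of three tracks form a track. So do the projections
  of a track to $T^t_A$, or to the line joining two given points of
  $\partial\FF_n$.
\item If tracks starting at $p$ and $q$ meet after $m$ steps, then
  $\delta(p,q)\leq 2m$.
\end{itemize}
Occasionally a track will consist of vertices of subdivisions of the
trees. We then {\it round} it, replacing each point by an endpoint of
the edge that contains it. Consecutive pointed trees stay at bounded
distance.

\begin{lemma}\label{monotone}
If $p',q'$ are vertices on $[p,q]$ then
$\delta_T(p',q')\leq\delta_T(p,q)$.
\end{lemma}

\begin{proof}
There is a closed path of length $\delta_T(p,q)$ with a track from $p$
to $q$. Its median with closed tracks through $p'$ and $q'$ joins $p'$
and $q'$.
\end{proof}

\begin{lemma}\label{restrict}
Let $A$ be a free factor of rank $\geq 2$ and let $p,q$ be vertices of
valence $\geq 3$ in $T_A$. Then
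$\delta_{T_A}(p,q)\lesssim\delta_T(p,q)$.
\end{lemma}

\begin{proof}
Project a track from $p$ to $q$ to the minimal subtrees of $A$ and
round it.
\end{proof}

Let $f:U\to V$ send vertices to vertices and edges to nontrivial reduced
edge paths. Two directions at a vertex are in the same {\it gate} if
they have the same image. A segment or a line is {\it legal} if $f$
embeds it. Following \cite{S}, $f$ is {\it foldable} if every vertex has
at least three gates. Then every legal segment extends to a legal line.
A {\it foldable sequence} is a sequence $W_0\to\dots\to W_m$ in which
all compositions are foldable. In such a sequence gates and legality
refer to the map to $W_m$.

If a foldable map is not an isomorphism, take two edges that leave a
vertex in the same gate and identify their longest initial segments with
a common image. The induced map is again foldable. Repeating this we
factor $f$ into a foldable sequence $U=W_0\to\dots\to W_m=V$, called a
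{\it fold sequence} \cite{stallings,S}. Each edge of $W_{i+1}$ is
crossed at most twice by the edges of $W_i$. We always fix a base vertex
$p$ in the first tree, use its images as base vertices in the others,
and write
$$d(f)=d((U,p),(V,f(p))).$$
For a single fold $W_i\to W_{i+1}$ this number is bounded.

Finally, a subgraph of a tree {\it carries} a free factor system,
namely the conjugacy classes of the nontrivial stabilizers of its
components. A proper subgraph carries a proper system. Chains of free
factor systems have bounded length.

\section{Folding lemmas}\label{lemmas}

\begin{lemma}\label{drag}
Let $W_0\to\dots\to W_m=V$ be a foldable sequence and let $V^t$ be a
path with $V^0=V$. There are paths $W_i^t$ with $W_i^0=W_i$ and foldable
sequences $W^t_0\to\dots\to W^t_m=V^t$ so that:
\begin{enumerate}[(1)]
\item the maps commute with the collapses, when $W_i^t$ is subdivided at
  the preimages of the vertices of $V^t$, and
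\item if a line is legal in $W_i$, the line with the same ends is legal
  in $W_i^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider one step. Given a collapse $V\to V'$, collapse
in each $W_i$ all segments that map to points of $V'$. A legal line maps
isomorphically to a line in $V$, and the same is true afterwards. Every
vertex of the new tree is the image of an old vertex. So it is the
center of three rays that pairwise form legal lines, and it has three
gates.

Now suppose we are given a collapse $\hat V\to V$. Let $p$ be a vertex
of $W_i$. Its image in $V$ is blown up to a finite tree in $\hat V$, and
the gates at $p$ correspond to $k\geq 3$ distinct edges leaving this
finite tree. Let $H_p$ be the convex hull of their midpoints, and let
$Y_p$ be the convex hull of the branch points of $H_p$. Replace $p$ by a
copy of $Y_p$, and attach each edge at $p$ to the point of $Y_p$ closest
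to its gate. Call the result $\hat W_i$. Map it to $\hat V$ by the
inclusion on each $Y_p$ and by geodesics on the old edges. The new
vertices are branch points of $H_p$, so they have three gates. A legal
line passes through $H_p$ from one leaf to another, so it stays legal.

If $p$ maps to $q\in W_j$ then $H_p\subset H_q$, and branch points of
$H_p$ are branch points of $H_q$. The inclusions $Y_p\subset Y_q$ extend
over the old edges to the required map $\hat W_i\to\hat W_j$.
\end{proof}

We say that the sequence is {\it dragged} along the path. Base vertices
are dragged along a track in $W_0^t$ and its images.

In a path of trees, an edge present at time $t$ either lives on at time
$t+1$ or is collapsed. In the second case it {\it dies} at time $t+1$.
An edge is {\it old} if it has lived since time 0, and otherwise it is
{\it new}. The endpoints of an edge form two tracks. They meet when the
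edge dies, and for a new edge they also meet in the past. A track cannot
pass a living edge, so (1) implies:

\begin{itemize}
\item[$(*)$] As long as an edge of $W_j^t$ lives, it is crossed by the
  same edges of $W_i^t$, the same number of times ($i\leq j$). In
  particular, new edges cross only new edges, and when an edge dies all
  edges that it ever crossed have died.
\end{itemize}

\begin{lemma}\label{pullback}
There is a bounded integer $C_0\geq 1$ so that if $f:W\to V$ is foldable
and $\sigma$ is a legal edge path, then
$\delta_W(\sigma)\leq C_0\,\delta_V(f(\sigma))$.
\end{lemma}

\begin{proof}
There is a path $V^t$ of length $\delta_V(f(\sigma))$ along which two
tracks starting at the endpoints of $f(\sigma)$ meet. Drag $f$ along it.
Extend $\sigma$ to a legal line. At all times this line in $W^t$ is
identified with the line in $V^t$ having the same ends. Project the two
tracks to the line, view them in $W^t$, and round.
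\end{proof}

Now fix a proper free factor system $\B$, possibly empty. A {\it
$\B$-tree} is a tree in which $\B$ is carried by a subgraph. The edges
of the core of this subgraph are {\it black} and the others are {\it
red}. Thus an edge is black exactly when it lies on the axis of an
element conjugate into $\B$. A subgraph is {\it large} if its union with
the black subgraph carries a system strictly bigger than $\B$. A reduced
path that crosses a red edge twice in the same direction has large
image, since it contains a fundamental domain of an axis through that
edge.

A {\it $\B$-map} is a foldable map between $\B$-trees for which all
black lines are legal. It takes the black subgraph homeomorphically to
the black subgraph, and it takes large subgraphs to large subgraphs. All
maps in its fold sequence are $\B$-maps. Black edges have images of
bounded length. For a $\B$-map $f:U\to V$ let
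$$\size(f)=\max\{\delta_V(f(e))\mid e\text{ is a red edge of }U\}.$$
By Lemmas \ref{monotone} and \ref{pullback}, in a foldable sequence of
$\B$-maps
\begin{equation}\label{sizes}
\size(W_i\to W_j)\leq C_0\size(W_0\to W_m).
\end{equation}
We say $f$ is {\it mixing} if the image of every large subgraph contains
all red edges. A mixing map followed by any $\B$-map is mixing.

\begin{lemma}\label{mixing}
Assume $\B$ is not the system of vertex groups of a one-edge free
splitting. For every $M$ there is $c=c(M,n)$ so that the following
holds. If a $\B$-map is a composition of $c$ mixing maps, then every
large subgraph contains an edge whose image crosses each red edge at
least $M$ times in the same direction.
\end{lemma}

\begin{proof}
By the assumption on $\B$, the complement of any red edge is large. So
under a mixing map each red edge is crossed by at least two different
red edges. Hence after $k+1$ mixing maps the edges of a large subgraph
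together cross each red edge at least $2^k$ times. Once $2^k>6n$, one of
them crosses some red edge three times, so its image is large by itself.
Now apply the same count to this image.
\end{proof}

From now on $M=8C_0+2$ and $c=c(M,n)$. A $\B$-map is {\it long} if it is
a composition of $c$ mixing maps.

\section{The estimate for a basis}\label{bases}

\begin{thm}\label{key}
Let $U,V$ be trees, let $\rho\geq 1$, and let $f$ be an equivariant map
from the vertices of $U$ to the vertices of $V$. Suppose that
$\delta_V(f(p),f(q))\leq\rho$ for every edge $[p,q]$ of $U$. Then
$d((U,p),(V,f(p)))\lesssim\rho$ for every vertex $p$.
\end{thm}

Taking $U=R_\phi$, $V=R$ and $f$ the identity of $\FF_n$, we get:

\begin{cor}\label{basis}
$|\phi|\lesssim\max_i\|\phi(a_i)\|$.
\end{cor}

Note that the conclusion of the theorem for one vertex $p$ implies it
for all. We argue by induction on $n$. For a given $n$ we prove the
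theorem for pairs of $\B$-trees by downward induction on the proper free
factor system $\B$; the last case is $\B=\emptyset$. So for the rest of
this section $U$ and $V$ are $\B$-trees. The theorem is known in ranks
$2,\dots,n-1$, and for pairs of $\A$-trees whenever $\A$ is proper and
strictly bigger than $\B$.

\subsection{Reduction to foldable maps}

\begin{lemma}\label{reduce}
It suffices to prove $d(f)\lesssim\size(f)$ for $\B$-maps $f$. If $\B$
is the system of vertex groups of a one-edge free splitting, the theorem
holds for $\B$-trees.
\end{lemma}

\begin{proof}
We modify $(U,p)$ and $f$ a bounded number of times. Each time $(U,p)$
moves a distance $\lesssim\rho$ in $\K$, the vertex $f(p)$ moves a
distance $\lesssim\rho$ in $\delta_V$, and the hypothesis is kept up to
a bounded factor.

{\it Case 1: $\B=\emptyset$.} After a bounded move $U$ is the Cayley
tree of a basis $b_i$. Let $x=f(p)$. The sum of the displacement
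functions of the $b_i$ on $V$ is convex and proper. Let $y$ be an
extreme point of the set where it is minimal. At most $n$ of the $2n$
segments $[y,b_i^{\pm1}y]$ start in any given direction, and exactly $n$
do for at most one direction. So they use at least three directions, and
sending $p$ to $y$ defines a foldable map.

It remains to see that $\delta_V(x,y)\lesssim\rho$. The sum does not
increase along $[x,y]$. If the last edge of $[x,y]$ is not on all the
axes, then the displacement of some $b_i$ decreases along it. Hence
$[x,y]\subset[x,b_ix]$ and Lemma \ref{monotone} applies. Otherwise, let
$x'$ be the first point of $[x,y]$ lying on the axes of both $b_1$ and
$b_2$. Then $[x,x']\subset[x,b_ix]$ for $i=1$ or 2. Since the action is
free, the overlap of the two axes is shorter than the sum of the
translation lengths. So $[x',y]$ is covered by three translates of
$[x,b_1x]$ or of $[x,b_2x]$.

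{\it Case 2: $\B\neq\emptyset$.} In each black component of the quotient
graph choose a vertex, of valence $\geq 3$ in that component unless it
is a circle. After a bounded move that does not change the black
subgraph, all red edges have their endpoints at the chosen vertices.

A vertex $q\in U_B$, $[B]\in\B$, is moved a bounded distance by some
nontrivial $b\in B$, and $[f(q),bf(q)]$ contains the projection of
$f(q)$ to $V_B$. So we may assume that $f(q)\in V_B$. When $B$ has rank
$\geq 2$ we may also assume that $f(q)$ has valence $\geq 3$ in $V_B$.
Lemma \ref{restrict} and the theorem for $B$ then give a path of pointed
$B$-trees of length $\lesssim\rho$ from $U_B$, based at the chosen
vertex $q$, to $(V_B,f(q))$. Follow this path, keeping the red edges
attached to the orbit of the base vertex. When $B$ is cyclic, simply
identify $(U_B,q)$ with $(V_B,f(q))$.

Now $U$ consists of copies of the subtrees $V_B$ together with red
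edges. Each red edge joins points $x\in V_B$ and $y\in V_{B'}$ with
$\delta_V(x,y)\lesssim\rho$. Since $V$ is a $\B$-tree, $V_B$ and
$V_{B'}$ are disjoint, and $[x,y]$ contains the bridge $[x',y']$ between
them. We move the attaching point from $x$ to $x'$ as follows. Take a
closed path $V^t$ of length $\lesssim\rho$ with a track from $x$ to
$x'$. Put the other orbits of attaching points on closed tracks, and
project all these tracks to the appropriate minimal subtrees. Attaching
the red edges to the trees $V_B^t$ gives a path in $\K$ of the same
length.

When this has been done for both ends of all red edges, map the black
subtrees by inclusion and the red edges to the bridges. Every vertex has
either three black directions, or two black directions and a red one in
a third gate. So this is a $\B$-map, of size $\lesssim\rho$.

Finally, a one-edge free splitting is determined by its vertex groups.
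If $\B$ is their system, then both $U$ and $V$ collapse to this
splitting and the bridge has bounded length. So the last $U$ is at
bounded distance from $V$.
\end{proof}

We now assume that $\B$ is as in Lemma \ref{mixing}.

\subsection{Maps that are not long}

\begin{lemma}\label{not long}
If a $\B$-map $f$ is not long then $d(f)\lesssim\size(f)$.
\end{lemma}

\begin{proof}
Let $W_0\to\dots\to W_m$ be a fold sequence. First suppose $f$ is not
mixing. Then some large subgraph that contains the black edges has a
proper image in $W_m$. Its images in the $W_i$ carry a nondecreasing
sequence of proper systems $\A_i$, all strictly bigger than $\B$. So the
sequence is a bounded concatenation of single folds and of segments on
which $\A_i$ is constant. To each such segment we apply \eqref{sizes}
and the theorem for $\A_i$-trees.

In general, cut the fold sequence greedily into minimal mixing segments
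and a remainder that is not mixing. There are fewer than $c$ mixing
segments. Each is a map that is not mixing followed by a single fold.
\end{proof}

\subsection{The part that is destroyed}

Let $W_0\to\dots\to W_m=V$ be a fold sequence of a $\B$-map of size
$\rho$, and drag it along a path $V^t$, $0\leq t\leq\rho$. Let $\tau_i$
be the first time by which the edges of $W_i$ that have died form a
large subgraph, with $\tau_i=\infty$ if there is no such time. By $(*)$,
$$\tau_0\geq\tau_1\geq\dots\geq\tau_m\geq 1.$$

Collapsing the new edges of $W_j^t$ gives the same splitting as
collapsing the dead edges of $W_j$. So if $t<\tau_j$ then $W_j^t$ is a
$\B$-tree and it has an old red edge. Edges keep their colors up to this
time. For $i\leq j$ the map $W_i^t\to W_j^t$ is a $\B$-map, by Lemma
\ref{drag}(2), and
\begin{equation}\label{crude}
\size(W_i^t\to W_j^t)\lesssim\rho.
\end{equation}
Indeed, following endpoints back in time shows that the image in $V^t$
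of a new edge has $\delta\leq 2t$, and that of an old red edge has
$\delta\leq\rho+2t$. Now apply Lemma \ref{pullback}.

\begin{lemma}\label{dying}
If $\tau_j<\infty$ then $d(W_j\to V)\lesssim\rho$.
\end{lemma}

\begin{proof}
We descend a staircase in the diagram of trees $W_i^t$. Put $i_0=m$.
Given $i_k$, let $t_k=\tau_{i_k}-1$, and let $i_{k+1}$ be the largest
$i\geq j$ for which $W_i^{t_k}\to W_{i_k}^{t_k}$ is long. When there is
no such $i$, put $K=k$ and $i_{K+1}=j$, and stop. We have
$t_0\leq\dots\leq t_K<\rho$ and $\B$-maps
$$g_k:W_{i_{k+1}}^{t_k}\to W_{i_k}^{t_k},\qquad 0\leq k\leq K.$$
The trees in consecutive $g_k$ are joined by pieces of the paths
$W_{i_k}^t$. At the end we return to time 0 along $W_j^t$. Therefore
$$d(W_j\to V)\leq 2\rho+\sum_k d(g_k).$$

A dragged fold $W_i^t\to W_{i+1}^t$ with $t<\tau_{i+1}$ is not long,
since by $(*)$ an old red edge is crossed at most twice. So each $g_k$
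is a composition of at most two maps that are not long, and Lemma
\ref{not long} gives $d(g_k)\lesssim\size(g_k)$. For $k\geq K-1$ we use
\eqref{crude}. The remaining terms add up to $\lesssim\rho$ by the
following claim.

{\it Claim.} For $k\leq K-2$ we have $t_{k+2}>t_{k+1}$ and
$\size(g_k)\lesssim t_{k+2}-t_k$.

In the domain of $g_{k+1}$ consider the new edges together with the old
edges that die by time $t_{k+2}+1$. This subgraph is large, by the
definition of $t_{k+2}$. By Lemma \ref{mixing} it contains an edge $e$
so that $g_{k+1}(e)$ crosses every red edge at least twice. One of these
red edges is old, so $e$ is old, and it dies by time $t_{k+2}+1$. On the
other hand, $g_{k+1}(e)$ does not lie in a forest of the quotient graph,
so $e$ cannot die in a single step. Thus $t_{k+2}>t_{k+1}$.

Now let $x$ be a red edge in the domain of $g_k$. If $x$ dies by time
$t_{k+1}$, its image in $V^{t_k}$ has $\delta\leq 2(t_{k+1}-t_k)$.
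Otherwise, at time $t_{k+1}$ it lies in a translate of $g_{k+1}(e)$. By
Lemma \ref{monotone} its image in $V^{t_{k+1}}$ has $\delta\leq
2(t_{k+2}+1-t_{k+1})$, and so its image in $V^{t_k}$ has $\delta\leq
2(t_{k+2}+1-t_k)$. Lemma \ref{pullback} finishes the proof of the Claim.
\end{proof}

\subsection{The part that is spelled out}

\begin{lemma}\label{halving}
Let $f$ be a $\B$-map of size $\rho$. Either $d(f)\lesssim\rho$, or
there is a $\B$-map $f'$ with $\size(f')\leq\rho/2$ and
$d(f)-d(f')\lesssim\rho$.
\end{lemma}

\begin{proof}
We may assume $f$ is long. In a fold sequence $W_0\to\dots\to W_m=V$ let
$j$ be the least index so that $W_0\to W_j$ is long. By Lemma \ref{not
long}, $d(W_0\to W_j)\lesssim\rho$. By Lemma \ref{mixing} some red edge
of $W_0$ maps to a legal segment $[p,q]\subset W_j$ that crosses each
red edge at least $M$ times in the same direction. Choose a closed path
$V^t$ of length $\rho$ with a track from the image of $p$ to the image
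of $q$, and drag the fold sequence along it. If $\tau_j<\infty$ we are
done by Lemma \ref{dying}.

So let $j'\geq j$ be the largest index with $\tau_{j'}=\infty$. Either
$j'=m$ or Lemma \ref{dying} applies to $j'+1$. In both cases
$d(W_{j'}\to V)\lesssim\rho$.

Extend $[p,q]$ to a legal line $L$, oriented from $p$ to $q$. At all
times we identify $L\subset W_j^t$ with its image in $V^t$. Projecting
our track to $L$ gives a track $x^t$. Every vertex $r$ of $W_j$ on $L$
is the origin of a legal ray in a third gate. The centers $r^t$ of this
ray and the two halves of $L$ form a track on $L$, whose image in $V^t$
is closed. Thus $x^0=p^0$ and $x^\rho=q^\rho$.

Some red edge of $W_j$ never dies. Let $e_1<\dots<e_M$ be translates of
it on $[p,q]$, all crossed in the same direction, and let $r_i$ be the
initial vertex of $e_i$. The living edges $e_i$ keep the tracks in the
order $r_1^t<\dots<r_M^t<q^t$. Two tracks on a line cannot change order
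without meeting. So there is a first time $s_i$ when $x^t=r_i^t$, and
$s_1\leq\dots\leq s_M\leq\rho$. Choose $i$ with $s_{i+2}-s_i\leq
2\rho/(M-2)$ and fix $t=s_i$. The segment
$\sigma=[r_i^t,r_{i+2}^t]\subset W_j^t$ contains $e_i$ and $e_{i+1}$, so
it has large image in the quotient graph. The tracks $x$ and $r_{i+2}$
leave from its endpoints and meet at time $s_{i+2}$. Hence
$$\delta_{V^t}(\sigma)\leq\frac{4\rho}{M-2}=\frac\rho{2C_0}.$$

Consider the $\B$-map $h:W_j^t\to W_{j'}^t$. We have
$d(f)-d(h)\lesssim\rho$, and $\size(h)\lesssim\rho$ by \eqref{crude}. If
$h$ is not mixing we are done by Lemma \ref{not long}. Otherwise, let
$W$ be the first term of a fold sequence of $h$ so that $W_j^t\to W$ is
mixing, and let $f':W\to W^t_{j'}$ be the rest. Again $d(W_j^t\to
W)\lesssim\rho$. Every red edge of $W$ lies in the image of a translate
of $\sigma$. By Lemmas \ref{monotone} and \ref{pullback},
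$\size(f')\leq\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Sizes are positive integers, so repeated use of Lemma \ref{halving}
ends in its first alternative. This gives
$d(f)\lesssim\rho+\rho/2+\rho/4+\cdots$ for every $\B$-map of size
$\rho$. By Lemma \ref{reduce} the induction is complete.
\end{proof}

\section{Finite sets}\label{sets}

We write $\FF_m=\gen{a_1,\dots,a_m}$. The inclusion $Aut(\FF_m)\to
Aut(\FF_n)$ is Lipschitz. By Lemma \ref{restrict}, for $m\geq 2$ the two
resulting norms on $\FF_m$ are comparable. By Lemma \ref{monotone},
\begin{equation}\label{subword}
\|h\|\lesssim\|g\|\quad\text{whenever $h$ is a subword of the reduced
word $g$.}
\end{equation}

\subsection{Finding the free factor}

\begin{thm}\label{factor}
Let $U\subset\FF_n$ be a set with $\|u\|\leq\rho$ for all $u\in U$, and
let $A$ be the smallest free factor containing $U$. There is an
automorphism $\chi$ with $|\chi|\lesssim\rho$ and $\chi(A)=\FF_m$, where
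$m$ is the rank of $A$.
\end{thm}

\begin{proof}
We induct on $n$, and we may assume $1\neq A\neq\FF_n$. Let $\Gamma$ be
the based Stallings graph of $A$. Counting the base point as a vertex,
it has a bounded number of topological edges. The loops representing $U$
cover $\Gamma$, by the minimality of $A$. So every topological edge is
labeled by a subword of some $u^{\pm1}$.

Wedge $\Gamma$ with loops representing a basis of a complement of $A$,
and fold the result to the rose by ordinary Stallings folds,
$\Gamma_0\to\Gamma_1\to\cdots$. Let $\Gamma_i$ be the first graph onto
which $\Gamma$ maps. The map $\Gamma\to\Gamma_i$ is an immersion, so
each topological edge of $\Gamma_i$ is a bounded concatenation of pieces
of topological edges of $\Gamma$. By \eqref{subword}, every based loop
in $\Gamma_i$ that crosses a bounded number of topological edges has
norm $\lesssim\rho$. The same is then true in $\Gamma_{i-1}$.

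The image of $\Gamma$ in $\Gamma_{i-1}$ represents a proper free factor
$A'\supset A$. Extend a maximal tree of this image to a maximal tree of
$\Gamma_{i-1}$. We get a basis of $\FF_n$ that contains a basis of $A'$
and consists of elements of norm $\lesssim\rho$. By Corollary
\ref{basis}, an automorphism of length $\lesssim\rho$ takes $A'$ to some
$\FF_k$, $k<n$. The image of $U$ still has norms $\lesssim\rho$. If
$k=1$ then $A=A'$, and otherwise we apply the induction hypothesis in
$\FF_k$.
\end{proof}

\subsection{Shortening}

We need the following standard consequence of Rips' theory. The
structure of the tree is described in \cite{stable,guirardel}, and the
automorphism is constructed in \cite{RS}; see \cite{perin} for the
relative setting.

\begin{thm}[Rips, Rips-Sela]\label{rs}
Let $\FF_n$ act minimally and without a global fixed point on an
$\R$-tree $T$. Assume that tripod stabilizers are trivial and that arc
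stabilizers are trivial or maximal cyclic. Let $H$ be a finitely
generated subgroup that fixes a point $o$ and is not contained in a
proper free factor. If $T$ is not simplicial, there is $\alpha\in
Aut(\FF_n)$ that is the identity on $H$ and satisfies
$$\sum_i d_T(o,\alpha(a_i)o)<\sum_i d_T(o,a_io).$$
\end{thm}

We apply it to a limit of metrics that count subwords in place of
letters. The conclusion is in the spirit of the cut equations of
Kharlampovich and Myasnikov \cite{KM}.

\begin{prop}\label{pieces}
Let $U$ be a finite set not contained in a proper free factor. There is
$k=k(n,U)$ so that every $\phi$ agrees on $U$ with an automorphism
$\psi$ for which each $\psi(a_i)$ is a product of at most $k$ letters
and subwords of the words $\phi(u)^{\pm1}$, $u\in U$.
\end{prop}

\begin{proof}
We may assume $H=\gen U$ is not cyclic. Indeed, we can pass to
$\FF_n*\gen s$, add $s$ to $U$ and put $\phi(s)=s$. An automorphism that
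agrees with $\phi$ on $U$ preserves $\FF_n$, which is the smallest free
factor containing either $U$ or $\phi(U)$. At the end we delete the
letters $s^{\pm1}$ from the products.

Let $d_\phi$ be the word metric on $\FF_n$ whose generators are the
letters and the subwords of the $\phi(u)^{\pm1}$. Projection to a
geodesic of the Cayley tree $R$ does not increase $d_\phi$. So for
$r\in[p,q]\subset R$ we have
\begin{equation}\label{additive}
d_\phi(p,r)+d_\phi(r,q)\leq d_\phi(p,q)+1.
\end{equation}
In particular these metrics are uniformly hyperbolic. Among the
automorphisms that agree with $\phi$ on $U$, choose $\psi$ to minimize
$\lambda=\sum_id_\phi(1,\psi(a_i))$. We must show that $\lambda$ is
bounded independently of $\phi$.

If not, take $\phi_j$ and $\psi_j$ with $\lambda_j\to\infty$. Let
$\FF_n$ act on $(\FF_n,d_{\phi_j}/\lambda_j)$ through $\psi_j$. An
ultralimit based at 1 is an $\R$-tree $(T_\infty,o)$. The group $H$
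fixes $o$, and $\sum_id(o,a_io)=1$.

Suppose $g\neq 1$ fixes a point $x=\lim x_j$. The segment
$[x_j,\psi_j(g)x_j]$ contains a fundamental domain of the axis of
$\psi_j(g)$. By \eqref{additive}, $x_j$ is within $o(\lambda_j)$ of this
axis, and fundamental domains have $d_{\phi_j}$-length $o(\lambda_j)$.
So the fixed set of $g$ is the limit of the axes. It contains no tripod,
and it is also fixed by the roots of $g$. If $g$ and $h$ fix a common
arc, then the axes of $\psi_j(g)$ and $\psi_j(h)$ overlap in many
fundamental domains of each, so $g$ and $h$ commute. Thus arc
stabilizers are trivial or maximal cyclic.

Since $H$ is not cyclic, it fixes only $o$. Hence there is no global
fixed point, and the minimal subtree $T$ contains $o$. If $T$ is not
simplicial and $\alpha$ is given by Theorem \ref{rs}, then
$\psi_j\alpha$ is shorter than $\psi_j$ for some $j$, a contradiction.

So $T$ is simplicial. Let $e=[o,y]$ be an edge, with $y=\lim y_j$. Its
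stabilizer $\gen g$ is nontrivial because $H$ is not in a proper free
factor. Both 1 and $y_j$ are within $o(\lambda_j)$ of the axis of
$\psi_j(g)$. So there are integers $m_j$ such that the isometry
$z=\lim\psi_j(g)^{m_j}$ of $T_\infty$ takes $y$ to $o$. Consider the
one-edge splitting given by $e$, and let $\alpha_j$ be the Dehn twist by
$g^{m_j}$ that is the identity on the vertex group containing $H$.
Remove the orbit of the interior of $e$ from $T$. Map the component of
$o$ to $T_\infty$ by the identity, and the component of $y$ by $z$. This
extends to a 1-Lipschitz map $T\to T_\infty$ that collapses the orbit of
$e$, and it is equivariant when $\FF_n$ acts on the target through
$\lim\psi_j\alpha_j$. Some segment $[o,a_io]$ crosses a translate of
$e$. So $\psi_j\alpha_j$ is shorter than $\psi_j$ for some $j$, again a
contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
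Replacing $U$ by its image under a fixed automorphism only changes the
constant. So we may assume that the smallest free factor containing $U$
is $\FF_m$. Let $\rho=\max\|\phi(u)\|$. By Theorem \ref{factor} there is
$\chi$ with $|\chi|\lesssim\rho$ and $\chi\phi(\FF_m)=\FF_m$. If $m\leq
1$ we are done, after inverting $a_1$ if necessary. Otherwise the
elements $\chi\phi(u)$ have norm $\lesssim\rho$ in $\FF_m$. Apply
Proposition \ref{pieces} in $\FF_m$ to the restriction of $\chi\phi$. By
\eqref{subword} and Corollary \ref{basis}, the resulting $\psi\in
Aut(\FF_m)$ has length $\lesssim k\rho$. Extend it by the identity to
$\FF_n$. Then $\chi^{-1}\psi$ agrees with $\phi$ on $U$.
\end{proof}

\section{Consequences}

\begin{thm}\label{one class}
For a fixed conjugacy class $\alpha$, the least word length of an
element of $Out(\FF_n)$ that takes $\alpha$ to $\Phi(\alpha)$ is
$\asymp\|\Phi(\alpha)\|$. In particular, if $\alpha$ has finite
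stabilizer then $|\Phi|\asymp\|\Phi(\alpha)\|$.
\end{thm}

\begin{proof}
Fix $u\in\alpha$, choose a lift $\phi$ of $\Phi$ with
$\|\phi(u)\|=\|\Phi(\alpha)\|$, and apply the Main Theorem to
$U=\{u\}$. For the other inequality, note that every element of
$Out(\FF_n)$ has a lift of comparable length.
\end{proof}

A generic conjugacy class has trivial stabilizer \cite{KSS}. At the
other extreme, let $\alpha$ be the boundary of an orientable surface
with one boundary component. Its stabilizer is the mapping class group,
and the theorem says that the distance from $\Phi$ to this subgroup is
$\asymp\|\Phi^{-1}(\alpha)\|$.

A generator changes $\|\beta\|$ by a bounded amount, for every conjugacy
class $\beta$. So we also get the counterpart of Theorem \ref{white}:
$$|\Phi|\asymp\sup_\beta\big(\|\Phi(\beta)\|-\|\beta\|\big).$$

\begin{thm}\label{subwords}
If each $\phi(a_i)$ is a product of at most $k$ subwords of the reduced
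words $\psi(a_j)^{\pm1}$, then $|\phi|\lesssim k(|\psi|+1)$.
\end{thm}

\begin{proof}
We have $\|\psi(a_j)\|\lesssim|\psi|+1$. Now use \eqref{subword} and
Corollary \ref{basis}.
\end{proof}

Conjugate mapping classes have a conjugator of linear length
\cite{MM2,tao}. Here is a statement of that kind in $Aut(\FF_n)$.

\begin{thm}\label{conjugator}
If each of the tuples $(u_1,\dots,u_m)$ and $(v_1,\dots,v_m)$ is part of
a basis, there is $\phi$ with $\phi i_{u_j}\phi^{-1}=i_{v_j}$ for all $j$
and $|\phi|\lesssim\max_j(|i_{u_j}|+|i_{v_j}|)$.
\end{thm}

\begin{proof}
Apply the Main Theorem with $U=\{a_1,\dots,a_m\}$ to each of the two
tuples.
\end{proof}

\section{Final remarks}\label{remarks}

\subsection{Transvections}

For $g\in\FF_n$ let $\tau_g\in Out(\FF_n*\gen s)$ fix $\FF_n$ and send
$s$ to $sg$. These are the automorphisms that are missed by Theorem
\ref{product}. We have $|\tau_g|\asymp\|g\|$. For the upper bound, move
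one end of the edge $s$ along a track, as in Lemma \ref{reduce}. For the
lower bound, take a path between the two Cayley trees and project the
end $s^{-\infty}$ to the minimal subtrees of $\FF_n$. This gives a track
from 1 to $g$. So the metric on this one subgroup of $Out(\FF_{n+1})$
determines the word metrics on $Aut(\FF_n)$ and $Out(\FF_n)$.

\subsection{Questions}

We do not prove that $\|g\|$ can be estimated up to a bounded factor in
polynomial time. By Corollary \ref{basis} this is equivalent to the same
problem for word length in $Aut(\FF_n)$.

The constant in Proposition \ref{pieces} comes from a limiting argument
and depends on $U$. It would be interesting to know whether
$|\phi|_U\lesssim\max_{u\in U}(\|u\|+\|\phi(u)\|)$ holds with a constant
that depends only on $n$. Theorem \ref{conjugator} gives this when $U$
is part of a basis.

\end{document}
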